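\documentclass[12pt,letterpaper]{amsart}
\usepackage{palatino, amssymb, mathrsfs, microtype}
\numberwithin{equation}{section}

\newcommand{\point}{\vspace{2mm}\par\noindent\refstepcounter{equation}{\theequation.} }
\newcommand{\tpoint}[1]{\point{\bf #1. ---} }
\newcommand{\epoint}[1]{\point{\em #1.} }
\newcommand{\bpoint}[1]{\point{\bf #1.} }
\newcommand{\bpf}{\vspace{2mm}\noindent{\em Proof. }}
\newcommand{\epf}{\qed\vspace{8pt}}

\newcommand{\cm}{\mathscr{M}}
\newcommand{\cmbar}{\overline{\mathscr{M}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\oh}{\mathscr{O}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{H_{\mathrm{pure}}}
\newcommand{\Xbar}{\overline{X}}

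\title[Chow rings of covers of the moduli space of curves]{The Chow rings of finite \'etale covers of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $g\geq 3$, we embed the rational Chow groups of any product of $\lfloor g/2\rfloor$ Belyi curves in those of a finite \'etale cover of $\cm_g$. So in every such genus there are covers whose Chow rings are not finitely generated, even over $\Qbar$. From genus $6$ on, there are covers with Griffiths group of infinite rank. As $g$ grows, the covers acquire the cohomology, and the cycles modulo algebraic equivalence, of every abelian variety over $\Qbar$. Our cycles lie over the hyperelliptic locus, and we detect them on chains of genus $2$ curves.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Chow ring of $\cm_g$ was computed for $g\leq 5$ by Mumford, Faber and Izadi \cite{Mu,Fa,Iz}, for $g=6$ by Penev and Vakil \cite{PV}, and for $7\leq g\leq 9$ by Canning and Larson \cite{CL}. (Chow groups and cohomology have $\Q$-coefficients unless we say otherwise.) In these cases it is tautological, hence finitely generated. Penev and Vakil doubt that finite generation persists.

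Non-tautological classes are known on $\cm_{12}$ \cite{vZ} and on $\cm_g$ for $g\geq 16$ \cite{Ar}. They are detected in cohomology, which is finite-dimensional. Holomorphic forms do force infinite-dimensional Chow groups over $\C$, for instance on $\cm_{1,11}$ (see the survey \cite{La}). That argument gives nothing over $\Qbar$, and nothing modulo algebraic equivalence.

We show that once level structures are allowed, finite generation fails in both of these stronger senses, with no marked points and no boundary. The reason is a form of Murphy's law (compare \cite{Va}): every curve over $\Qbar$ contributes.

Fix an algebraically closed field $k\subset\C$. Write $B^*$ for cycles modulo algebraic equivalence, and $\Hp^j=W_jH^j$ for the lowest weight cohomology of a smooth variety. A {\em Belyi curve} is a connected finite \'etale cover of $\proj^1\setminus\{0,1,\infty\}$. Every smooth projective curve over $\Qbar$ has an open subset that is a Belyi curve \cite{Be}, and any finitely many Belyi curves are covered by a single one.

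\tpoint{Main Theorem}\label{t:main}{\em Let $g\geq 3$, let $n=\lfloor g/2\rfloor$, and let $X$ be a Belyi curve. There are a connected finite \'etale cover $Y\to\cm_g$, a smooth variety $Z$, and morphisms
$$X^n\stackrel{\varphi}{\longleftarrow}Z\stackrel{i}{\longrightarrow}Y,$$
with $i$ finite onto a component of the hyperelliptic locus of $Y$, such that
\begin{equation}\label{eq:Phi}
\Phi=i_*\varphi^*: A^j(X^n)\longrightarrow A^{j+g-2}(Y)
\end{equation}
is injective for all $j$. So are $\Phi:B^j(X^n)\to B^{j+g-2}(Y)$ and $\Phi:\Hp^j(X^n)\to\Hp^{j+2g-4}(Y)$. These three maps have left inverses that commute with the cycle class maps.}

\tpoint{Corollary}\label{c:main}{\em In each statement, $Y$ is a suitable connected finite \'etale cover of $\cm_g$.
\begin{enumerate}
\item[(a)] Let $g\geq 3$ and let $J$ be any abelian variety over $\Qbar$. An algebraic correspondence embeds $H^1(J)(2-g)$ in $H^{2g-3}(Y)$, and there is a homomorphism $J(k)\otimes\Q\to A^{g-1}(Y)$ with finite-dimensional kernel. If $J\neq0$, then $A^*(Y)$ is not finitely generated, even for $k=\Qbar$.
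\item[(b)] Let $g\geq 6$. The Griffiths group $\ker(B^g(Y)\to H^{2g}(Y))$ is infinite-dimensional, even for $k=\Qbar$.
\item[(c)] Let $V$ be a smooth projective variety over $\Qbar$ that is the image of a product of $N$ smooth projective curves, for instance an abelian variety of dimension $N$. If $g\geq 4N$, there are compatible injections $B^j(V)\to B^{j+g-2}(Y)$ and $H^j(V)(2-g)\to H^{j+2g-4}(Y)$ for all $j$. A cohomology class on $V$ is algebraic if and only if its image is.
\end{enumerate}}

The codimension $g-1$ in (a) is the first in which the tautological ring vanishes by Looijenga's theorem \cite{Lo}. By (c), the Hodge conjecture for smooth compactifications of the finite \'etale covers of all $\cm_g$ implies the Hodge conjecture for all abelian varieties over $\Qbar$.

We do not decide whether $A^*(\cm_g)$ itself is finitely generated. The cover is essential to our theorem, since no abelian variety appears in $\cm_g$ in this way (Proposition~\ref{p:fontaine}).

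\bpoint{New ingredients}
Graber and Pandharipande \cite{GP} detect a locus of double covers by restricting it to a boundary stratum where it becomes a diagonal, and \cite{vZ,Ar} carry this over to the interior. We start from the same idea and add three things.

{\em (i)} We push forward cycles from a cover of the hyperelliptic locus, and not just its fundamental class. This locus is the simplest stratum in \cite{PV}, where it contributes a single class. Its cross-ratios lift to any Belyi curve after a suitable nonabelian level structure is imposed. Here we rely on Boggi's congruence subgroup theorem \cite{Bo}. The realization of arbitrary curves by Hurwitz spaces goes back to Diaz, Donagi and Harbater \cite{DDH}.

{\em (ii)} We degenerate to a chain of genus $2$ curves. It is hyperelliptic exactly when its $g-2$ attaching points are Weierstrass points. The level structure turns each of these conditions into the equality of two points on an elliptic curve. One modulus on each link is left over, and it carries a copy of $X$.

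{\em (iii)} Apart from some torsion sections, the divisors where this family degenerates further are mirrors of a reflection group. A sign projector, like the one Scholl uses for modular forms \cite{Sl}, removes them. This is why we get a left inverse on Chow groups, with no appeal to Hodge theory.

\epoint{Example} Take $g=6$, and let $X$ cover an open subset of the Fermat cubic $F$. The chain has three links with $1+2+1$ attaching points, matching the codimension $4$ of the hyperelliptic locus. Schoen \cite{Sn} found infinitely many independent classes of codimension $2$ on $F^3$. They give infinitely many independent classes of codimension $6$ on a finite \'etale cover of $\cm_6$. In contrast, $A^j(\cm_6)=0$ for $j>4$ by \cite{PV}.

\bpoint{Structure of paper} The results we quote are in \S\ref{s:background}. In \S\ref{s:hurwitz} we construct a Hurwitz space mapping to $X$. In \S\ref{s:cover} we define $Y$ and $Z$ and outline the proof. The family of chains is studied in \S\ref{s:test}, and the left inverse is written down in \S\ref{s:sign}. The consequences are deduced in \S\ref{s:cor}.

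\section{Background}\label{s:background}

Finite \'etale covers do not change on passing from $k$ to $\C$, so we describe them topologically when convenient.

\bpoint{Background on cycles}\label{s:cycles}
On smooth quasi-projective varieties, each of $A^*$, $B^*$ and $\Hp^*$ has pullbacks, products and proper pushforwards. Each satisfies the projection formula, the self-intersection formula, and base change for transverse squares. We also use the following. (See \cite[\S\S1.8, 6, 10.3]{Fu} and \cite{De}.)

(i) Pullback along a finite flat surjection of degree $d$ has a left inverse, namely $1/d$ times pushforward.

(ii) If $D_1,\dots,D_m\subset V$ are smooth divisors, then restriction to $V\setminus\bigcup D_j$ is surjective, and its kernel is spanned by pushforwards from the $D_j$.

The proof of Theorem~\ref{t:main} uses only these properties and identities among algebraic cycles. We therefore write it for $A^*$; it applies word for word to $B^*$ and $\Hp^*$.

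\tpoint{Theorem (Boggi, \cite[Thm.~1.4(ii)]{Bo})}\label{t:boggi}{\em Let $\pi$ be the fundamental group of a closed surface of genus $2$, and let $\Gamma$ be a finite index subgroup of its mapping class group. There is a characteristic finite index subgroup $K\subset\pi$ such that $\Gamma$ contains every mapping class with trivial image in $\operatorname{Out}(\pi/K)$.}

\tpoint{Theorem (Schoen, \cite{Sn})}\label{t:schoen}{\em Let $F$ be the Fermat cubic over $\Qbar$, and $\ell\equiv1 \pmod 3$ a prime. The integral Chow group $CH^2(F^3)$ is infinite modulo $\ell$.}\vspace{2mm}

It follows that $B^2(F^3)$ is infinite-dimensional. Indeed, let $N$ be the quotient of $CH^2(F^3)$ by the divisible subgroup of algebraically trivial classes. Then $N/\ell N$ is infinite. The $\ell$-torsion of $N$ is a quotient of that of $CH^2(F^3)$, which is finite by Merkurjev--Suslin \cite{MS}. So $N$ cannot have finite rank. By specialization, the same holds over $k$.

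\bpoint{Background on hyperelliptic curves of compact type}\label{s:hyp}
We recall three standard facts. Let $\Sigma$ be a stable hyperelliptic curve of compact type, with involution $\iota$.

(i) The hyperelliptic locus is smooth of codimension $g-2$ at $\Sigma$. Its tangent space consists of the $\iota$-invariant first order deformations, and it is transverse to the boundary.

(ii) The involution fixes every node and $2g+2$ smooth points, which we call the Weierstrass points. Ordering these makes $\Sigma/\iota$ a point of $\cmbar_{0,2g+2}$. A node with smoothing parameter $s$ maps to a node with smoothing parameter $s^2$.

(iii) Such an ordering identifies $\operatorname{Jac}(\Sigma)[2]$ with the group of even subsets of $\{1,\dots,2g+2\}$ modulo complementation. A node divides the Weierstrass points into two odd sets $L$, $L^c$ of size at least $3$. It splits $\operatorname{Jac}(\Sigma)[2]$ into the even subsets of $L$ and the even subsets of $L^c$, and the first summand determines $L$.

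\section{A Hurwitz space in genus $2$}\label{s:hurwitz}

\point\label{s:legendre} We regard $X$ as a cover of $\cm_{0,4}$, with coordinate $t$. Let $E\to X$ be the Legendre elliptic curve, and $\xi:E\to\proj^1$ its double cover branched at $0,1,\infty,t$. By \S\ref{s:cycles}(i) we may replace $X$ by a connected finite \'etale cover. So we assume that $E$ has a section $y$ of order $3$.

\bpoint{The group $G$} Let
$$\Omega=\langle s_1,\dots,s_6\mid s_1^2=\dots=s_6^2=s_1\cdots s_6=1\rangle$$
be the orbifold fundamental group of a sphere with six points of order $2$. The words of even length form the fundamental group $\pi$ of its genus $2$ double cover. Elements of $\Omega\setminus\pi$ act on $H_1(\pi)$ by $-1$. Let $\chi:\Omega\to\{\pm1\}$ send $s_1,\dots,s_4$ to $-1$, and $s_5,s_6$ to $1$.

The genus $2$ mapping classes fixing each Weierstrass point form a finite index subgroup, whose quotient by the hyperelliptic involution is $\pi_1(\cm_{0,6})$. Forgetting the last two points maps this onto $\pi_1(\cm_{0,4})$. Let $\Gamma_X$ be the preimage of $\pi_1(X)$, a finite index subgroup of the genus $2$ mapping class group.

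\tpoint{Lemma}\label{l:group}{\em There is a characteristic finite index subgroup $K\subset\pi$ such that $G=\Omega/K$ and $G_0=\pi/K$ have the following properties.
\begin{enumerate}
\item[(a)] Every mapping class with trivial image in $\operatorname{Out}(G_0)$ lies in $\Gamma_X$.
\item[(b)] The centralizer of $G_0$ in $G$ is trivial.
\item[(c)] No two of the $s_j$ are conjugate in $G$.
\item[(d)] The character $\chi$ factors through $G$, and is trivial on the centralizers of $s_5$ and of $s_6$ in $G$.
\end{enumerate}}

\bpf Take $K_1$ as in Theorem~\ref{t:boggi} for $\Gamma_X$, and shrink it so that it maps to zero in $H_1(\pi,\Z/4)$. Put $Q=\pi/K_1$ and choose a prime $\ell$ not dividing $|Q|$. By Chevalley--Weil,
$$M=H_1(K_1,\F_\ell)\cong\F_\ell^2\oplus\F_\ell[Q]^2 .$$
Hence $M'=M/M^Q$ is a faithful $Q$-module with no nonzero invariants. Let $K=\ker(K_1\to M')$. It is characteristic in $\pi$, and (a) holds.

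A central element of $G_0$ acts trivially on $M'$, so lies in $M'$. It is then $Q$-invariant, so trivial. An element of $G\setminus G_0$ acts by $-1$ on the quotient $H_1(\pi,\Z/4)$ of $G_0$. This proves (b).

The abelianization $(\Z/2)^5$ of $\Omega$ is a quotient of $G$, and the $s_j$ are distinct in it. This proves (c), and shows that $\chi$ factors through $G$. Finally let $j\in\{5,6\}$ and suppose $\gamma\in G_0$ commutes with $s_j$. The class of $\gamma$ in $H_1(\pi,\Z/4)$ equals its own negative, so it is divisible by $2$, and $\chi(\gamma)=1$. Since $\chi(s_j)=1$, (d) follows. \epf

\point Let $\cD$ be the connected component, containing the cover given by $\Omega\to G$, of the Hurwitz space of $G$-covers $D\to\proj^1$ with six ordered branch points $b_1,\dots,b_6$. We normalize $(b_1,\dots,b_4)=(0,1,\infty,t)$. As $G$ has trivial center, $\cD$ is a fine moduli space, finite \'etale over $\cm_{0,6}$. For $D\in\cD$:
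\begin{itemize}
\item the stabilizers of the points over $b_j$ are the conjugates of $\langle s_j\rangle$;
\item $C=D/G_0$ is the genus $2$ curve branched at $b_1,\dots,b_6$, and $D\to C$ is \'etale;
\item $D/\ker\chi$ is the double cover of $\proj^1$ branched at $0,1,\infty,t$.
\end{itemize}

\tpoint{Proposition}\label{p:lift}{\em The map $t:\cD\to\cm_{0,4}$ lifts to $X$.}

\bpf An element $f\in\pi_1(\cD)\subset\pi_1(\cm_{0,6})$ fixes $\Omega\to G$ up to conjugation. So its outer action on $\Omega$ is represented by an automorphism inducing the identity on $G$. The restriction of this automorphism to $\pi$ represents one of the two lifts of $f$ to the genus $2$ mapping class group. That lift is in $\Gamma_X$ by Lemma~\ref{l:group}(a), so $f$ maps into $\pi_1(X)$. \epf

We fix such a lift $\cD\to X$ from now on.

\section{The cover of $\cm_g$, and structure of the argument}\label{s:cover}

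\bpoint{Chains}\label{s:chains}
A {\em chain} will mean a stable curve $C_1\cup\dots\cup C_{m+1}$ of genus $g$ in which consecutive components meet once and there are no other nodes. The components $C_1,\dots,C_n$ have genus $2$. If $g$ is even then $m+1=n$. If $g$ is odd then $m=n$, and $C_{n+1}$ has genus $1$. For $v\leq n$, let $r_v\in\{1,2\}$ be the number of nodes on $C_v$. Then
$$r_1+\dots+r_n=g-2 .$$
The {\em sides} of $C_v$ are the $r_v$ connected components of the union of the other components.

Divide $\{1,\dots,2g+2\}$ into consecutive blocks $I_1,\dots,I_{m+1}$, with $|I_v|=6-r_v$ for $v\leq n$, and $|I_{n+1}|=3$ if $g$ is odd. Put $L_j=I_1\cup\dots\cup I_j$ for $1\leq j\leq m$. For each $v\leq n$ choose an ordered six-tuple $S_v$ of indices as follows.
\begin{itemize}
\item If $r_v=2$, positions $1,\dots,4$ hold $I_v$, position $5$ holds an element of $I_{v-1}$, and position $6$ holds an element of $I_{v+1}$.
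\item If $r_v=1$, positions $1,\dots,4,6$ hold $I_v$, and position $5$ holds an element of the adjacent block.
\end{itemize}
This labels the sides of $C_v$, and the nodes on $C_v$, by the integers $j$ with $5\leq j\leq 4+r_v$.

\bpoint{The varieties $Y\subset Y^+$}
Identify $(\Z/2)^{2g}$ with the even subsets of $\{1,\dots,2g+2\}$ modulo complementation. Let $V_j$ and $V_j'$ be the subgroups of even subsets of $L_j$ and of $L_j^c$.

Stable curves $\Sigma$ of compact type with an isomorphism $(\Z/4)^{2g}\to\operatorname{Jac}(\Sigma)[4]$ form a smooth quasi-projective variety. (Until \S\ref{s:sign}, varieties may be disconnected.) Let $\cU$ be the open subset where every node splits $\operatorname{Jac}(\Sigma)[2]$ as $V_j\oplus V_j'$ for some $j$. Different nodes give different splittings, so the singular curves in $\cU$ form a union of smooth divisors $\partial_1,\dots,\partial_m$.

Let $Y^+$ parametrize points $\Sigma\in\cU$ together with $n$ connected \'etale $G$-torsors $P_1,\dots,P_n$ on $\Sigma$. Such torsors deform uniquely with $\Sigma$, and have no nontrivial automorphisms. They form an open part of the proper stack of twisted $G$-covers \cite{ACV}. So $Y^+$ is a smooth quasi-projective variety, \'etale over $\cU$. We keep the notation $\partial_j$ for the preimages in $Y^+$ of the boundary divisors. Their complement $Y$ is finite \'etale over $\cm_g$.

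\bpoint{The varieties $Z\subset Z^+$}
Let $\cH$ parametrize hyperelliptic curves in $\cU$ with an ordering of the Weierstrass points inducing the given level $2$ structure. It is smooth, and $\cH\to\cU$ is finite and unramified. By \S\ref{s:hyp}(iii), each node of a curve in $\cH$ divides the Weierstrass points as $L_j\sqcup L_j^c$. One of these two sets contains at most one element of $S_v$. So keeping only the points in $S_v$ gives a morphism $\cH\to\cm_{0,6}$ for each $v$. Define
$$Z^+=\cH\times_{(\cm_{0,6})^n}\cD^n ,$$
and let $Z\subset Z^+$ be the dense open set of smooth curves. Proposition~\ref{p:lift} gives $\varphi:Z^+\to X^n$.

Over $Z^+$ we have the universal curve $\Sigma$ and covers $D_v\to\proj^1$. We also have maps $f_v:\Sigma\to\proj^1$, obtained by dividing by $\iota$ and contracting to the $S_v$-pointed line. Let $P_v$ be the normalization of the total space $\Sigma\times_{\proj^1}D_v$, with its $G$-equivariant projection $q_v:P_v\to D_v$.

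We need one more piece of notation. Let $P$ be a $G$-torsor on a chain, and $z\in P$ a point over a node of $C_v$. Restrict $P$ to the side of $C_v$ attached at that node, and let $\mu(z)\subset G$ be the stabilizer of the connected component containing $z$.

\tpoint{Proposition}\label{p:Z}{\em Each $P_v$ is an \'etale $G$-torsor on $\Sigma$, connected on every fiber. The resulting map $i:Z^+\to Y^+$ is finite and unramified, of codimension $g-2$. At a point of $Z^+$ where $\Sigma$ is a chain:
\begin{enumerate}
\item[(a)] $P_v|_{C_v}$ is the normalization of $C_v\times_{\proj^1}D_v$;
\item[(b)] for $z\in P_v$ over a node of $C_v$, the group $\mu(z)$ is the stabilizer of $q_v(z)\in D_v$.
\end{enumerate}}

\bpf The total space $\Sigma$ is smooth by \S\ref{s:hyp}(i). The map $f_v$ factors through the universal curve over $\cmbar_{0,2g+2}$. On that curve, the preimage of a branch section $b_j$ consists of a marked section and of divisors lying over the boundary. By \S\ref{s:hyp}(ii), each of these pulls back to $\Sigma$ with multiplicity $2$. Since $D_v$ has ramification index $2$, Abhyankar's lemma and purity show that $P_v\to\Sigma$ is \'etale.

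On a smooth fiber, $\pi_1(\Sigma)$ consists of the even words in the orbifold generators at the $2g+2$ branch points. The monodromy of $P_v$ is obtained by killing the generators outside $S_v$. Since $2g+2>6$, it is surjective. So the smooth fibers of $P_v$, and hence all fibers, are connected. The map $i$ is finite and unramified because $Z^+\to\cU$ is, and $Y^+\to\cU$ is separated.

On a chain, $f_v$ restricts to the hyperelliptic map of $C_v$, which gives (a). It contracts the side labelled $j$ to $b_j$. So $\mu(z)$ is contained in the stabilizer of $q_v(z)$, which has order $2$. The neighbor of $C_v$ on that side has one Weierstrass point in $S_v$ and others outside $S_v$. A loop in its quotient around one point of each kind lifts to a closed loop. On nearby smooth curves, its monodromy is conjugate to $s_j$. Hence $\mu(z)\neq 1$, proving (b). \epf

\bpoint{How we will prove the Main Theorem~\ref{t:main}}\label{s:plan}
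With $E$, $\xi$ and $y$ as in \S\ref{s:legendre}, define open subsets of the fiber powers of $E$ over $X$ by
\begin{align*}
O_2&=\{(x_5,x_6)\in E^2: \ 0,1,\infty,t,\xi(x_5),\xi(x_6)\text{ are distinct}\},\\
O_1&=\{x_5\in E:\ (x_5,y)\in O_2\}.
\end{align*}
Then $O=\prod_v O_{r_v}$ is a dense open subset of $\cA=\prod_vE^{r_v}$, an abelian scheme of relative dimension $g-2$ over $X^n$. Write $O^2\subset\cA^2$ for their fiber squares over $X^n$, and $\Delta$ for the diagonal of either.

In \S\ref{s:test} we construct a family of chains $u:T\to Y^+$ and a finite map $\rho:T\to O^2$. We show that $\rho_*u^*$ is well defined on $A^*(Y)$, and that it sends $\Phi(\alpha)$ to a positive multiple of $[\Delta]\cdot\alpha$. In \S\ref{s:sign} we recover $\alpha$ from $[\Delta]\cdot\alpha$.

\section{The family of chains}\label{s:test}

\bpoint{One link} For $r\in\{1,2\}$, let $T_r$ parametrize the following data, where $5\leq j\leq 4+r$:
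\begin{itemize}
\item a cover $D\in\cD$, with $b_6=\xi(y)$ if $r=1$;
\item an isomorphism over $\proj^1$ from $D/\ker\chi$ to the fiber of $E$ at the image of $D$ in $X$, giving a map $h:D\to E$;
\item points $z_j\in D$ over $b_j$, with stabilizer $\langle s_j\rangle$;
\item points $p_j\in D$, subject only to $(h(p_j))_j\in O_r$.
\end{itemize}
The first three items form a finite \'etale cover of $O_r$, via $(h(z_j))_j$. So $T_r$ is smooth of dimension $2r+1$, and the map
$$\big((h(z_j))_j,\ (h(p_j))_j\big):T_r\longrightarrow O_r\times_XO_r$$
is finite. The images of the $p_j$ in $C=D/G_0$ are distinct, and do not lie over $\infty$.

\bpoint{The whole chain} Over $\prod_vT_{r_v}$, form a chain from the curves $C_v=D_v/G_0$, placing the node labelled $j$ at the image of $p_j$. If $g$ is odd, use a fixed elliptic curve for $C_{n+1}$. Let $T$ be the finite \'etale cover of $\prod_vT_{r_v}$ that also records:
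\begin{itemize}
\item a level $4$ structure for which $V_j$ is the $2$-torsion of $\operatorname{Jac}(C_1\cup\dots\cup C_j)$ and $V_j'$ is that of the remaining components, for $1\leq j\leq m$;
\item for each $v\leq n$ and each side of $C_v$, a connected \'etale double cover of that side, with a marked point over the node on $C_v$.
\end{itemize}
We obtain a finite map $\rho:T\to O^2$, and $\dim T=n+2(g-2)$.

Define a connected $G$-torsor $P_v$ on the chain as follows. Over $C_v$, it is the induced torsor $G\times^{G_0}D_v$, which contains $D_v$ as a component. Over the side labelled $j$, it is induced from the chosen double cover along $\Z/2\cong\langle s_j\rangle\subset G$. We glue the marked point to $p_j$. By construction,
\begin{equation}\label{eq:mu}
\mu(p_j)=\langle s_j\rangle .
\end{equation}
These torsors define $u:T\to Y^+$, with image in $\partial_1\cap\dots\cap\partial_m$.

\tpoint{Lemma}\label{l:boundary}{\em If $\beta\in A^*(Y^+)$ restricts to zero on $Y$, then $u^*\beta=0$.}

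\bpf By \S\ref{s:cycles}(ii) we may assume that $\beta$ is pushed forward from some $\partial_j$. Since $u$ factors through $\partial_j$, the class $u^*\beta$ is a multiple of $c_1(u^*\oh(\partial_j))$. The line bundle $u^*\oh(\partial_j)$ is the product of the two tangent lines at the $j$th node, so it is enough to show that these are torsion.

On the fixed elliptic curve this is clear. On $C_v$, let $x$ be the coordinate on $\proj^1$. The quadratic differential $dx^2/\prod_{b_l\neq\infty}(x-b_l)$ is regular, and vanishes only over $\infty$. So it trivializes the square of the cotangent line at each node. \epf

The next proposition is where the level structure does its work. An attaching point over $b_j$ only gives $h(p_j)=\pm h(z_j)$, and the contributions of the two signs could cancel in \S\ref{s:sign}. The torsors select one sign.

\tpoint{Proposition}\label{p:meet}{\em The maps $u$ and $i$ are transverse, and $R=T\times_{Y^+}Z^+$ is nonempty. At every point of $R$:
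\begin{enumerate}
\item[(a)] the covers $D_v\in\cD$ coming from $T$ and from $Z^+$ are the same;
\item[(b)] $h(p_j)=h(z_j)$ on every link, for every $j$.
\end{enumerate}}

\bpf {\em Transversality.} Since $Y^+\to\cU$ and $Z^+\to\cH$ are \'etale, we may check this in $\cU$. By \S\ref{s:hyp}(i), the normal space to $\cH$ at a hyperelliptic chain is the $(g-2)$-dimensional space of anti-invariant deformations. Moving one attaching point on a genus $2$ component away from its fixed point is anti-invariant. These $g-2$ deformations are independent. They are tangent to $T$, because the $p_j$ move freely and $D_v\to C_v$ is \'etale.

{\em Nonemptiness.} Choose a point of each $T_{r_v}$ with $p_j=z_j$. The resulting chain is hyperelliptic. Label its Weierstrass points on $C_v$ by $I_v$, in such a way that for $v\leq n$ the point in position $l$ of $S_v$ lies over $b_l$. Lift the induced level $2$ structure to level $4$. With the $D_v$, this is a point of $Z^+$.

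By Proposition~\ref{p:Z}, its torsor $P_v$ restricts to $G\times^{G_0}D_v$ on $C_v$, and satisfies \eqref{eq:mu}. So over the side labelled $j$, the component of $P_v$ through $p_j$ is a connected double cover, from which $P_v$ is induced. These double covers give a point of $T$ with the same image in $Y^+$.

{\em Proof of (a).} Take a point of $R$. The level structure ensures that $T$ and $Z^+$ number the components of the chain in the same way. Fix $v$. Let $D$ and $D'$ be the $v$th covers coming from $T$ and from $Z^+$, and let $P=P_v|_{C_v}$.

There are two $G$-equivariant maps of degree $2$,
$$q:P=G\times^{G_0}D\to D,\quad (\gamma,d)\mapsto\gamma d,\qquad\text{and}\qquad q_v:P\to D' .$$
Each is the quotient by an involution of $P$ that commutes with $G$ and lifts the hyperelliptic involution of $C_v$. For $q$, the involution is $(\gamma,d)\mapsto(\gamma s_1,s_1d)$. For $q_v$, use Proposition~\ref{p:Z}(a).

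The product of the two involutions is an automorphism of the torsor $P$. The monodromy group of $P$ is $G_0$, so by Lemma~\ref{l:group}(b) this automorphism is trivial. Hence there is a $G$-equivariant isomorphism $D\cong D'$ carrying $q$ to $q_v$. It respects the order of the branch points by Lemma~\ref{l:group}(c). So $D$ and $D'$ are the same point of $\cD$.

{\em Proof of (b).} By Proposition~\ref{p:Z}(b) and \eqref{eq:mu}, the stabilizer of $p_j\in D$ is $\langle s_j\rangle$. By Lemma~\ref{l:group}(c), $p_j$ lies over $b_j$, so $p_j=\gamma z_j$ for some $\gamma\in G$. The stabilizer of $z_j$ is also $\langle s_j\rangle$, so $\gamma$ commutes with $s_j$. By Lemma~\ref{l:group}(d), $\chi(\gamma)=1$. Therefore $h(p_j)=h(z_j)$. \epf

\point Replace $Z^+$ by one of its connected components over which $R$ is nonempty, and shrink $Z$ and $R$ accordingly. By Proposition~\ref{p:meet}, $R$ is smooth of dimension $n+g-2=\dim O$, and it maps finitely into the irreducible variety $\Delta\subset O^2$. Let $c>0$ be the degree of $R\to\Delta$. By Proposition~\ref{p:meet}(a), the maps $R\to X^n$ through $Z^+$ and through $O^2$ agree. Base change and the projection formula now give
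\begin{equation}\label{eq:diag}
\rho_*u^*i_*\varphi^*\alpha=c\,[\Delta]\cdot\alpha\quad\text{in }A^*(O^2),\qquad\text{for all }\alpha\in A^*(X^n).
\end{equation}

\section{The sign projector: $\Phi$ is injective}\label{s:sign}

To finish the proof of the Main Theorem~\ref{t:main}, we need the following.

\tpoint{Proposition}\label{p:trace}{\em There is a linear map $\tau:A^{j+g-2}(O^2)\to A^j(X^n)$ with $\tau([\Delta]\cdot\alpha)=\alpha$ for all $\alpha$.}

\bpf Let $W_r$ be the group of $r\times r$ signed permutation matrices, acting on $E^r$. Then $W=\prod_vW_{r_v}$ acts on $\cA$ over $X^n$. Define an operator on $A^*(\cA^2)$ by
$$e=\frac1{|W|^2}\sum_{\sigma,\sigma'\in W}\det(\sigma)\det(\sigma')\,(\sigma,\sigma')_* .$$
It kills every class that is invariant under a reflection in either copy of $W$.

We claim that $e$ kills the kernel of $A^*(\cA^2)\to A^*(O^2)$. The complement of $O^2$ is a union of smooth divisors of two kinds.

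The first kind is given by $2x_j=0$, or by $x_5=\pm x_6$, in one factor $E^{r_v}$ of one copy of $\cA$. Such a divisor is fixed pointwise by a reflection. So every class pushed forward from it is invariant under that reflection.

The second kind is given by $x_5=\pm y$ in a factor with $r_v=1$. This divisor is a section of the projection forgetting $x_5$. So a class pushed forward from it has the form $[x_5=\pm y]\cdot\beta$, with $\beta$ pulled back along that projection. As $y$ is torsion, the sections $y$ and $-y$ have the same class in $A^1(E)$. So the class is invariant under $x_5\mapsto-x_5$.

The claim follows from \S\ref{s:cycles}(ii). Let $p:\cA^2\to X^n$ be the projection. For $\beta\in A^*(O^2)$, the class
$$\tau_0(\beta)=p_*\big([\Delta]\cdot e(\overline\beta)\big)$$
is thus independent of the extension $\overline\beta$ of $\beta$ to $\cA^2$.

Now $e[\Delta]=|W|^{-1}\sum_\sigma\det(\sigma)[\Gamma_\sigma]$, where $\Gamma_\sigma$ is the graph of $\sigma$. On each fiber of $p$, the intersection number of $\Gamma_\sigma$ with $\Delta$ is $\deg(1-\sigma)=\det(1-\sigma)^2$. Hence
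$$\tau_0([\Delta]\cdot\alpha)=\Big(\prod_vd_{r_v}\Big)\alpha,\qquad d_r=\frac1{|W_r|}\sum_{\sigma\in W_r}\det(\sigma)\det(1-\sigma)^2 .$$
For $r=1$ only $\sigma=-1$ contributes, and $d_1=-4/2=-2$. For $r=2$ only $-1$ and the two rotations of order $4$ contribute, and $d_2=(16+4+4)/8=3$. Take $\tau=\tau_0/\prod_vd_{r_v}$. \epf

Given $\beta\in A^*(Y)$, choose an extension $\beta^+$ to $Y^+$, and set
$$\Psi(\beta)=c^{-1}\,\tau(\rho_*u^*\beta^+).$$
This is well defined by Lemma~\ref{l:boundary}. By \eqref{eq:diag} and Proposition~\ref{p:trace}, $\Psi\circ\Phi$ is the identity. The same formula defines compatible left inverses on $B^*$ and $\Hp^*$. Finally, $Z$ is connected, so we may replace $Y$ by the component containing $i(Z)$. This proves Theorem~\ref{t:main}. \qed

\section{Consequences}\label{s:cor}

Write $\Xbar$ for the smooth compactification of $X$. For $l\leq n$, a projection $X^n\to X^l$ has a section, so pullback along it is injective.

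\epoint{Proof of Corollary~\ref{c:main}(a)} By Belyi's theorem we may choose $X$ so that $J$ is an isogeny factor of $\operatorname{Jac}(\Xbar)$. Then $H^1(J)\subset H^1(\Xbar)=\Hp^1(X)$. The kernel of $J(k)\otimes\Q\to A^1(\Xbar)\to A^1(X)$ is finite-dimensional, because $\Xbar\setminus X$ is finite. Now apply Theorem~\ref{t:main}. If $J\neq0$, then $J(\Qbar)$ has infinite rank \cite{FJ}, so $A^{g-1}(Y)$ is infinite-dimensional. \qed

\epoint{Proof of Corollary~\ref{c:main}(b)} Here $n\geq3$. Choose $X$ with $\Xbar=F$, the Fermat cubic. By Theorem~\ref{t:schoen}, $B^2(F^3)$ is infinite-dimensional. The kernel of $B^2(F^3)\to B^2(X^3)$ comes from the N\'eron--Severi groups of finitely many surfaces, so it is finite-dimensional. By Theorem~\ref{t:main}, $B^g(Y)$ is infinite-dimensional, while $H^{2g}(Y)$ is not. \qed

\epoint{Proof of Corollary~\ref{c:main}(c)} Choose $X$ so that $\Xbar$ has positive genus and covers all $N$ curves. Then the Chow motive $h(V)$ is a summand of $h(\Xbar)^{\otimes N}$. A base point $o\in\Xbar$ gives a decomposition $h(\Xbar)=\mathbf 1\oplus h^1\oplus\mathbb L$. Put $M=\mathbf 1\oplus h^1$. Since $h^1\neq0$, the intersection pairing splits $\mathbb L$ off $h^1\otimes h^1$. So $h(\Xbar)$ is a summand of $M^{\otimes2}$. As $n\geq2N$, $h(V)$ is a summand of $M^{\otimes n}$.

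The kernel of the restriction $B^*(\Xbar^n)\to B^*(X^n)$ is spanned by the classes supported where some coordinate lies in $\Xbar\setminus X$. All points of $\Xbar$ are algebraically equivalent to $o$, so this is exactly the kernel of the projector onto $M^{\otimes n}$. Hence $B^*(M^{\otimes n})\cong B^*(X^n)$, and in the same way $H^*(M^{\otimes n})\cong\Hp^*(X^n)$. Theorem~\ref{t:main} now gives the injections. They have left inverses commuting with the cycle class maps, which gives the last assertion. \qed\vspace{2mm}

We end by showing that (a) fails for the trivial cover. The descent step in the proof is the one used for intermediate Jacobians in \cite{ACMV}.

\tpoint{Proposition}\label{p:fontaine}{\em Let $C$ be a smooth projective curve over $\Qbar$, and $\gamma\in A^j(C\times\cmbar_g)$ a cycle over $\Qbar$. Then $\gamma_*:H^1(C)\to H^{2j-1}(\cmbar_g)$ is zero. The same holds with $\cm_g$ in place of $\cmbar_g$.}

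\bpf Cycles on $C\times\cm_g$ extend to $C\times\cmbar_g$, so it suffices to prove the first statement. Taking the disjoint union of Galois conjugates, we may assume that $C$ and $\gamma$ are defined over $\Q$.

The kernel of $\gamma_*$ is a Hodge substructure of $H^1(C)$, so it corresponds to an abelian subvariety $J_0\subset\operatorname{Jac}(C)$. This is defined over $\Q$, since $\gamma_*$ is Galois-equivariant in $\ell$-adic cohomology. For every $\ell$, the rational Tate module of $J=\operatorname{Jac}(C)/J_0$ embeds in $H^{2j-1}(\cmbar_g,\Q_\ell(j))$. That representation is unramified away from $\ell$, because $\cmbar_g$ is smooth and proper over $\Z$. So $J$ has good reduction everywhere, and $J=0$ by Fontaine's theorem \cite{Fo}. \epf

\end{document}
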